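\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\len}{length}

\title{Zeros of systems of $p$-adic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, over any fixed $p$-adic field, $r$ forms of degree at most $d$ have a common non-trivial zero once the number of variables exceeds a constant multiple of $r^d$. The diagonalization method of Brauer, Leep--Schmidt and Wooley gives an exponent of $r$ that is exponential in $d$. Our result holds at every prime, including $p\le d$. The proof replaces the given equations by a minimal model in weighted variables, and then constructs smooth zeros of that model from linear subspaces on its equations of lower degree.
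\end{abstract}

\maketitle

\section{Introduction}

Over a $p$-adic field $K$, a system of homogeneous equations has a non-trivial solution as soon as it has enough variables. This is a theorem of Brauer \cite{Br}, and it leads to the invariant
\[
v_{d,r}(K):=\min\left\{V \;\middle|\; \begin{array}{c}\text{any $r$ forms over $K$ of positive degree at most $d$}\\ \text{in more than $V$ variables have a common non-trivial zero}\end{array}\right\}.
\]
Norm forms show that $v_{d,r}(K)\ge d^2r$, and the classical values $v_{2,1}=4$ and $v_{3,1}=9$ attain this bound. Artin conjectured that equality always holds. Ax and Kochen \cite{AK} proved this for $\Qp$ when $p$ is large in terms of both $d$ and $r$. However, Terjanian \cite{Te} found a quartic counterexample over $\mathbb Q_2$, and Arkhipov--Karatsuba \cite{ArK} showed that the conjecture fails badly when $d$ is large compared with $p$.

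For a fixed prime, the basic quantitative question is how quickly $v_{d,r}$ grows with $r$. Leep and Schmidt \cite{LS} obtained $v_{d,r}(\Qp)=O_d(r^{2^{d-1}})$ by refining Brauer's argument, and Wooley \cite{Wo} showed that more than $(rd^2)^{2^{d-1}}$ variables suffice for $r$ forms of degree $d$. For cubic forms, the exponent $4$ was lowered to $3$ by Schmidt \cite{Sch}, and recently to $2$ by Dietmann \cite{Di} for $p\ge5$ and by Dietmann--Wooley \cite{DW} for all $p$. To our knowledge, every bound in the literature for general degree has an exponent that grows exponentially with $d$. We show that an exponent of at most $d$ suffices.

\begin{theorem}[Appears as Theorem \ref{thm:main}]\label{thm:intro}
Let $K$ be a finite extension of $\Qp$ and let $d\ge1$. There is a constant $C(d,K)$ such that, for all $r\ge 1$,
\[
v_{d,r}(K)\le C(d,K)\,r^{2^{\lfloor\log_2d\rfloor}}\le C(d,K)\,r^d.
\]
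\end{theorem}

For $d=2,3$ this recovers the quadratic order of growth in \cite{Le,DW}. For $4\le d\le7$ it gives $O(r^4)$, whereas Wooley's exponents range from $8$ to $64$. The constant depends on $p$ and is very large in terms of $d$, so we do not improve the known bounds for a single form.

\medskip
The proof has two parts. First, given a precision $p^k$, we replace the congruences to be solved by a system of equations in additional, weighted variables. The size of this system is independent of $k$, and the system is \emph{stable}: no combination of its equations is a short sum of products modulo the equations of lower degree. This construction extends the minimal models of Birch--Lewis \cite{BL}, Schmidt \cite{Sch} and Koll\'ar \cite{Ko} by allowing us to divide non-linear forms by $p$. Stability is a $p$-adic version of the relative rank condition of Lampert--Ziegler \cite{LZ}.

Second, we prove that stable systems have smooth zeros. Bik--Draisma--Snowden \cite{BDS} showed that forms of sufficiently high strength have Zariski dense zeros. For Theorem \ref{thm:intro} we need a threshold which is linear in the number of equations, and which ignores the equations of lower degree.

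\begin{theorem}[A special case of Theorem \ref{thm:smooth}]\label{thm:intro2}
For each $d$ and $p$ there is an integer $C$ with the following property. Let $g$ be a system over $\Zp$ of degrees at most $d$, having $N_{\ge e}$ equations of degree at least $e$. Suppose that $g$ is $(1,T)$-stable in the sense of Definition \ref{def:stable}, with $T_e=CN_{\ge e}$. Then every zero of $g$ modulo $p^C$ is congruent modulo $p$ to a non-singular zero over $\Zp$.
\end{theorem}

At small primes one cannot expect a non-singular zero modulo $p$. We therefore work in small $p$-adic discs on the variety of the lower degree equations. If a disc contains no suitable zero, then some combination of the remaining equations has a Taylor series which is a short sum of products. To turn this local statement into a global one, we recover a form from its Taylor series at finitely many points of a linear subspace (Proposition \ref{prop:recover}). Such a subspace is itself a zero of a stable system of lower degree, so it is supplied by induction. The one deep external input is the theorem of Chen--Ye \cite{CY} comparing partition rank with analytic rank.

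We also deduce a version of Warning's second theorem modulo prime powers.

\begin{theorem}[Appears as Corollary \ref{cor:count}]
If $r$ polynomials of degree at most $d$ in $n$ variables have a common zero modulo $p^k$, then they have at least $p^{k(n-Cr^d)}$ common zeros modulo $p^k$, where $C$ depends only on $d$ and $p$.
\end{theorem}

Section \ref{sec:background} introduces weighted systems, their planes and charts, and two counting lemmas. Section \ref{sec:models} constructs stable models. Section \ref{sec:smooth} proves Theorem \ref{thm:intro2}, and Section \ref{sec:bounds} combines the two parts.

\section{Background}\label{sec:background}

Fix a prime $p$, on which all constants may depend. We give $\Zp^n$ its Haar probability measure. A vector is \emph{primitive} if it is non-zero modulo $p$. Congruences between polynomials or power series are meant coefficientwise. We write $\Zp\langle y\rangle$ for the ring of power series over $\Zp$ whose coefficients tend to zero.

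\subsection{Weighted systems and stability}

Give each variable $X_k$ of $\Zp[X]=\Zp[X_1,\dots,X_n]$ a positive integer weight $w_k$. A \emph{form} in $X$ is a polynomial that is homogeneous for these weights, and $[P]_e$ denotes the part of $P$ of weighted degree $e$.

\begin{definition}
A \emph{system} is a list $g=(g_1,\dots,g_N)$ of forms in $\Zp[X]$ with specified degrees $e_i\ge1$. We write $N_{\ge e}(g)$ for the number of $i$ with $e_i\ge e$, and $g_{<e}$ for the subsystem of degrees less than $e$. A point $z\in\Zp^n$ is an \emph{$L$-smooth zero} if $g(z)=0$ and the Jacobian matrix satisfies
\[
J_g(z)\,\Zp^n\supseteq p^L\Zp^N.
\]
\end{definition}

The last condition is unchanged if the matrix is altered by a multiple of $p^{L+1}$.

\begin{definition}\label{def:stable}
Let $\kappa\ge1$ be an integer and let $T=(T_e)$ be a sequence of non-negative real numbers. A system $g$ is \emph{$(\kappa,T)$-stable} if the following holds for all integers $e\ge1$ and $c,t\ge0$. Whenever $\alpha$ is a primitive vector and
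\begin{equation}\label{eq:stable}
p^c\sum_{i:\,e_i=e}\alpha_ig_i\equiv\sum_{j=1}^tA_jB_j \quad \bmod\ (p^{c+\kappa},\,g_{<e}),
\end{equation}
where $A_j,B_j\in\Zp[X]$ are forms of positive degrees adding up to $e$, we have $(c+\kappa)t\ge T_e$.
\end{definition}

Stability is preserved on decreasing $T$ and on passing to $g_{<e}$.

\subsection{Systems of planes}

Let $s=(s_0,\dots,s_M)$. For each $k$ and each multi-index $\mu$ with $|\mu|=w_k$, introduce a variable $U_{k\mu}$ of weight $w_k$, and put $U_k(s)=\sum_\mu U_{k\mu}s^\mu$. Expand
\[
g_i(U(s))=\sum_{|\mu|=e_i}g_{i\mu}(U)\,s^\mu .
\]
Each $g_{i\mu}$ is a form of degree $e_i$.

\begin{definition}
The \emph{system of $M$-planes} of $g$ is $g^{[M]}:=(g_{i\mu})_{i,\mu}$.
\end{definition}

When all weights are $1$, its zeros are the linear maps from $\Zp^{M+1}$ into the zero scheme of $g$. In general we identify a point $u$ with the tuple of polynomials $u(s)$. The differential of $g^{[M]}$ at $u$ is then
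\begin{equation}\label{eq:differential}
\nu(s)\longmapsto J_g(u(s))\,\nu(s).
\end{equation}

\begin{lemma}\label{lem:planes}
For all $d,M$ there is an integer $\kappa_0=\kappa_0(d,M)\ge0$ such that, if $g$ is $(\kappa,T)$-stable of degrees at most $d$, then $g^{[M]}$ is $(\kappa+\kappa_0,T)$-stable.
\end{lemma}

\begin{proof}
For $e\le d$ and a primitive vector $(\alpha_\mu)_{|\mu|=e}$, the polynomial $\sum_\mu\alpha_\mu\binom e\mu\sigma^\mu$ is non-zero. The set of primitive vectors is compact. Hence there is a $\kappa_0$ such that each of these polynomials has valuation at most $\kappa_0$ at some $\sigma\in\Zp^{M+1}$.

Suppose that $g^{[M]}$ satisfies \eqref{eq:stable} modulo $p^{c+\kappa+\kappa_0}$, with a primitive vector $(\alpha_{i\mu})$. The substitution $U_k(s)=(\sigma\cdot s)^{w_k}X_k$ preserves degrees and sends $g_{i\mu}$ to $\binom{e_i}\mu\sigma^\mu g_i$. For suitable $\sigma$, it sends $\sum\alpha_{i\mu}g_{i\mu}$ to $p^{c'}\sum\alpha_i'g_i$ with $\alpha'$ primitive and $c'\le\kappa_0$. Stability of $g$ gives $T_e\le(c+c'+\kappa)t\le(c+\kappa+\kappa_0)t$.
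\end{proof}

\subsection{Charts}

We record the form of the implicit function theorem that we need. The coordinates $y,v$ below carry the ordinary grading and need not respect the weights.

\begin{lemma}\label{lem:chart}
Let $z$ be an $L$-smooth zero of $f=(f_1,\dots,f_N)$, and let $\rho>L$ be an integer. There are linear coordinates $(y,v)\in\Zp^{n-N}\times\Zp^N$ on $\Zp^n$ and a series $\chi\in\Zp\langle y\rangle^N$ with $\chi(0)=0$ such that $\psi(y):=z+p^\rho(y,\chi(y))$ has the following properties.
\begin{enumerate}
\item[(a)] Every value of $\psi$ on $\Zp^{n-N}$ is an $L$-smooth zero of $f$.
\item[(b)] For $P\in\Zp[X]$, the degree $b$ part of $P\circ\psi$ is divisible by $p^b$.
\item[(c)] For $P\in\Zp[X]$, the series $p^{2\rho}\big(P(z+p^\rho(y,v))-P(\psi(y))\big)$ lies in the ideal of $\Zp\langle y,v\rangle$ generated by the $f_i(z+p^\rho(y,v))$.
\end{enumerate}
\end{lemma}

\begin{proof}
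Choose coordinates in which $J_f(z)=(0\ \ J_0)$, so that $p^LJ_0^{-1}$ is integral. Then
\[
f(z+p^\rho(y,v))=p^\rho J_0\big(v+R(y,v)\big),
\]
where $R$ has only terms of degree $b\ge2$. These are divisible by $p^{(b-1)\rho-L}$, and hence by $p^{b-1}$. The iteration $v\mapsto-R(y,v)$, started at $0$, converges to a series $\chi(y)$ with $\chi+R(y,\chi)=0$. Each iterate has zero constant term and has degree $b$ part divisible by $p^{b-1}$. Thus the degree $b$ part of $\psi$ is divisible by $p^b$, which gives (b). Part (a) follows from $\rho>L$.

For (c), write $v+R(y,v)=(I+pH)(v-\chi)$ with $H$ a matrix over $\Zp\langle y,v\rangle$. The matrix $I+pH$ is invertible, so the entries of $p^{\rho+L}(v-\chi)$ lie in the stated ideal. The difference $P(z+p^\rho(y,v))-P(\psi(y))$ lies in the ideal generated by the entries of $v-\chi$.
\end{proof}

We will also use Hensel's lemma. Let $\Phi\in\Zp\langle y\rangle^r$ and $D>2L$. If $\Phi(y)\equiv0\bmod p^D$ and the image of $J_\Phi(y)$ contains $p^L\Zp^r$, then $\Phi$ has a zero congruent to $y$ modulo $p^{D-L}$.

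\subsection{Congruences and partition rank}

The next lemma is a standard extension of Warning's theorem; compare \cite{CFS}.

\begin{lemma}\label{lem:warning}
Let $P_1,\dots,P_W\in\Zp[y]$ have ordinary degree at most $\Delta$ and vanish at $0$ modulo $p^D$. Then their common zeros modulo $p^D$ have measure at least $p^{-W\Delta p^D}$.
\end{lemma}

\begin{proof}
The polynomial $\prod_i\binom{P_i-1}{p^D-1}$ takes values in $\Zp$ and has degree at most $W\Delta p^D$. By Lucas's theorem, its reduction modulo $p$ is the indicator function of the set in question.

It therefore suffices to show that a $\Zp$-valued polynomial $\Theta$ of degree at most $\delta$, which is somewhere a unit, is a unit on a set of measure at least $2^{-\delta}$. This is clear if its values are constant modulo $p$. Otherwise some difference $\Theta(y+x)-\Theta(y)$ is somewhere a unit. By induction on $\delta$, it is a unit on a set of measure at least $2^{1-\delta}$. At each point of that set, one of $\Theta(y+x)$ and $\Theta(y)$ is a unit.
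\end{proof}

Call a multilinear form in $x_1,\dots,x_b$ a \emph{product} if it equals $A(x_I)B(x_{I^c})$, with $A,B$ multilinear and $I$ a non-empty proper subset of $\{1,\dots,b\}$.

\begin{theorem}[{Chen--Ye \cite[Theorem 1.1]{CY}}]\label{thm:CY}
For each $b\ge2$ there is a constant $\tau_b$ with the following property. Let $S$ be a $b$-linear form over $\Fp$, and suppose that the linear form $S(x_1,\dots,x_{b-1},\cdot)$ is zero with probability at least $p^{-a}$. Then $S$ is a sum of at most $\tau_ba$ products.
\end{theorem}

\begin{corollary}\label{cor:CY}
Let $S$ be a $b$-linear form over $\Zp$, with $b\ge2$. If $S(x_1,\dots,x_{b-1},\cdot)\equiv0\bmod p^\Lambda$ on a set of measure at least $p^{-a}$, then $S$ is congruent modulo $p^\Lambda$ to a sum of $O_{b,\Lambda}(a)$ products over $\Zp$.
\end{corollary}

\begin{proof}
We induct on $\Lambda$, the case $\Lambda=0$ being trivial. By Theorem \ref{thm:CY}, we may write $S=\sum_{j\le \tau_ba}A_jB_j+pS'$, where $A_j$ does not involve $x_b$.

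Start with the set of all $(x_1,\dots,x_{b-1})$ satisfying the given congruence, and impose the conditions $A_j\equiv0\bmod p^\Lambda$ one at a time. Each divides the measure by at most $p^\Lambda$. Indeed, fix all the variables except one on which $A_j$ depends. The corresponding slice of the current set is empty or a subgroup, and $A_j$ is additive on it. On the final set, which has measure at least $p^{-a(1+\Lambda \tau_b)}$, we have $S'(x_1,\dots,x_{b-1},\cdot)\equiv0\bmod p^{\Lambda-1}$. Now apply the inductive hypothesis to $S'$.
\end{proof}

\section{Stable models via graded orders}\label{sec:models}

In this section $x_1,\dots,x_n$ have weight $1$. Fix $d$ and positive rational numbers $\omega_1\le\dots\le\omega_d$.

\subsection{The cost of an order}

\begin{definition}
An \emph{order} is a graded subring $\B\subset\Qp[x]$ generated over $\Zp[x]$ by finitely many forms of degrees between $1$ and $d$. For $1\le e\le d$, put
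\[
\B_e^\circ:=\Zp[x]_e+\sum_{0<i<e}\B_i\B_{e-i},\qquad Q_e(\B):=\B_e/\B_e^\circ .
\]
Each $Q_e(\B)$ is finite, and the \emph{cost} of $\B$ is $\cost(\B):=\sum_{e=1}^d\omega_e\len Q_e(\B)$.
\end{definition}

\begin{example}
Let $F=q_0^2+p^2q_1^2+p^4q_2^2$, where the $q_i$ are integral quadratic forms. The order generated by $q_0/p^2$ and $q_1/p$ contains $F/p^4$, and its cost is at most $3\omega_2$. Thus a congruence of degree $4$ can sometimes be paid for in degree $2$.
\end{example}

\begin{lemma}\label{lem:adjoin}
Let $\B'=\B[\beta]$, where $\beta$ is a form of degree $i$ with $1\le i\le d$ and $p^c\beta\in\B$. Then $\len Q_i(\B')\le\len Q_i(\B)+c$, and $Q_e(\B)\to Q_e(\B')$ is surjective for $e\ne i$.
\end{lemma}

\begin{proof}
We have $\B'_i=\B_i+\Zp\beta$. In any other degree, a monomial in the generators that involves $\beta$ is a product of two elements of positive degree.
\end{proof}

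\subsection{Minimal orders}

\begin{theorem}[Stable models]\label{thm:model}
Let $F_1,\dots,F_r\in\Zp[x]$ be forms of positive degree at most $d$, and let $k\ge2d-1$. There is a system $g=(g_1,\dots,g_N)$ of degrees $e_i\le d$, in the variables $x$ and further variables $y_i$ of weight $e_i$, such that:
\begin{enumerate}
\item[(a)] $\sum_i\omega_{e_i}\le(2d-1)r\omega_d$;
\item[(b)] every zero $(\xi,\eta)\in\Zp^{n+N}$ of $g$ satisfies $F_j(\xi)\equiv0\bmod p^k$ for all $j$;
\item[(c)] $g$ is $(1,T)$-stable, where $T_e=\omega_e/\omega_{\lfloor e/2\rfloor}$ for $2\le e\le d$ and $T_1$ is arbitrary.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\gamma(k)$ be the least cost of an order containing every $F_j/p^k$, and let $\B$ attain it. Write each $Q_e(\B)$ as a direct sum of non-trivial cyclic groups. Lift their generators to forms $\beta_1,\dots,\beta_N\in\B$, where $\beta_i$ has degree $e_i$ and its class has order $p^{k_i}$.

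Define $\pi:\Zp[x,y]\to\B$ by $y_i\mapsto\beta_i$. By induction on the degree, $\pi$ is surjective, and $\B_e^\circ$ is the image of the degree $e$ forms in $x$ and those $y_j$ with $e_j<e$. Choose such a form $f_i$ with $\pi(f_i)=p^{k_i}\beta_i$, and set
\[
g_i:=f_i-p^{k_i}y_i .
\]

(a) Let $\B'$ be the order generated by the modules $p^{2e-1}\B_e$ for $1\le e\le d$. It contains every $F_j/p^{k-2d+1}$. Moreover,
\[
\B'_e=p^{2e-1}\B_e+(\B')_e^\circ\qquad\text{and}\qquad(\B')_e^\circ\supseteq p^{2e-2}\B_e^\circ,
\]
the inclusion holding because $(2i-1)+(2(e-i)-1)=2e-2$. Hence multiplication by $p^{2e-1}$ induces a surjection $Q_e(\B)\to Q_e(\B')$ which kills the elements of order $p$. Each cyclic summand therefore contributes a drop of at least $1$ in length, and so
\[
\gamma(k-2d+1)\le\gamma(k)-\sum_i\omega_{e_i}.
\]
On the other hand, Lemma \ref{lem:adjoin} gives $\gamma(k)\le\gamma(k-2d+1)+(2d-1)r\omega_d$.

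(b) Induction on $e_i$ shows that $\eta_i=\beta_i(\xi)$. Thus every element of $\B$, and in particular $F_j/p^k$, is integral at $\xi$.

(c) Suppose that \eqref{eq:stable} holds with $\kappa=1$. Write it as an identity between forms of degree $e$, set $y_i=0$ whenever $e_i\ge e$, apply $\pi$, and divide by $p^{c+1}$. We obtain
\begin{equation}\label{eq:beta}
\beta:=\sum_{i:\,e_i=e}\alpha_ip^{k_i-1}\beta_i\ \in\ \sum_{j=1}^t\frac{\pi(A_j)}{p^{c+1}}\,\pi(B_j)+\B_e^\circ .
\end{equation}
As $\alpha$ is primitive, the class of $\beta$ in $Q_e(\B)$ is non-zero. In particular $t\ge1$, and so $e\ge2$.

We may assume that $\deg A_j\le e/2$ for each $j$. Let $\B''$ be obtained from $\B$ by adjoining all the $\pi(A_j)/p^{c+1}$. The map $Q_e(\B)\to Q_e(\B'')$ is surjective by Lemma \ref{lem:adjoin}, and it kills $\beta$ by \eqref{eq:beta}. The same lemma now gives
\[
\cost(\B'')\le\cost(\B)+(c+1)t\,\omega_{\lfloor e/2\rfloor}-\omega_e.
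\]
Minimality of $\B$ forces $(c+1)t\ge T_e$.
\end{proof}

\section{Smooth zeros via planes}\label{sec:smooth}

The following example shows why we do not look for non-singular zeros over the residue field.

\begin{example}
Consider $\sum_{i=1}^m(a_i^pb_i-a_ib_i^p)(c_i^pd_i-c_id_i^p)$, a form of degree $2p+2$ in $4m$ variables. Both factors of every summand vanish on $\Fp^{4m}$. Thus every $\Fp$-point is a singular zero, however large $m$ is.
\end{example}

Dietmann and Wooley \cite{DW} meet a related difficulty for cubic forms at $p=2$, and overcome it by lifting singular zeros with the help of the Hessian. We will use Taylor coefficients of all orders up to a fixed bound.

\subsection{Series with many singular zeros}

\begin{lemma}\label{lem:singular}
Let $\Lambda\ge1$ be an integer and let $\phi\in\Zp\langle y_1,\dots,y_m\rangle$. Suppose that
\[
Z:=\{y\in\Zp^m\mid \phi(y)\equiv0\ \text{and}\ \nabla\phi(y)\equiv0\bmod p^{\Lambda^2}\}
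\]
has measure at least $p^{-a}$. Then there are a point $y_0\in\Zp^m$ and homogeneous polynomials $A_j,B_j\in\Zp[y]$, of positive degrees less than $\Lambda$, such that
\[
\phi(y_0+py)\equiv\sum_{j=1}^tA_j(y)B_j(y)\bmod p^\Lambda,\qquad t=O_\Lambda(a).
\]
\end{lemma}

\begin{proof}
Choose a coset of $p^\Lambda\Zp^m$ in which $Z$ has relative measure at least $p^{-a}$, and a point $y_0\in Z$ in this coset. Then $Z':=\{y\in\Zp^m\mid y_0+p^\Lambda y\in Z\}$ has measure at least $p^{-a}$. Write $\phi(y_0+y)=\sum_b\phi_b(y)$ with $\phi_b$ homogeneous of degree $b$. The term $p^b\phi_b$ vanishes modulo $p^\Lambda$ when $b\le1$ or $b\ge\Lambda$.

Fix $2\le b<\Lambda$, and let $S(x_1,\dots,x_b):=\partial_{x_1}\cdots\partial_{x_b}\phi_b$. This is an integral multilinear form with $S(y,\dots,y)=b!\,\phi_b(y)$. By repeated use of Cauchy--Schwarz, the tuples $(y,x_1,\dots,x_{b-1})$ satisfying
\[
y+\sum_{i\in I}x_i\in Z'\quad\text{for all } I\subseteq\{1,\dots,b-1\}
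\]
have measure at least $p^{-2^{b-1}a}$. For such a tuple, take the alternating sum of $(\nabla\phi)(y_0+p^\Lambda\,\cdot\,)$ over these $2^{b-1}$ points. The result is divisible by $p^{\Lambda^2}$, hence by $p^{\Lambda b}$. The terms $\phi_{b'}$ with $b'<b$ contribute zero, and those with $b'>b$ contribute multiples of $p^{\Lambda b}$. The term $\phi_b$ contributes $\pm p^{\Lambda(b-1)}S(x_1,\dots,x_{b-1},\cdot)$. Thus
\[
S(x_1,\dots,x_{b-1},\cdot)\equiv0\bmod p^\Lambda .
\]
By Corollary \ref{cor:CY}, $S$ is congruent modulo $p^\Lambda$ to a sum of $O_\Lambda(a)$ products. Restricting to the diagonal and multiplying by $p^b/b!\in\Zp$ gives the required expression for $p^b\phi_b$. Now sum over $b$.
\end{proof}

\subsection{Recovering a form from its Taylor series}

On affine space, a form of degree $e$ is the degree $e$ part of its Taylor series at any point. This is the mechanism behind the rank bounds of Cohen--Moshkovitz \cite{CM} and Kazhdan--Lampert--Polishchuk \cite{KLP}. On a variety $f=0$, the Taylor series acquires extra terms coming from the polars of $f$, and there are too many of these for our purposes. We show that they cancel in a suitable combination of Taylor series taken along a plane.

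\begin{proposition}\label{prop:recover}
Let $e\ge1$ and $M=2e-1$. There are a finite set $\Gamma\subset\{1\}\times\Zp^M$, coefficients $\lambda_s\in\Zp$ for $s\in\Gamma$, and an integer $c_0\ge0$, all depending only on $e$ and $p$, with the following property.

Let $f$ be a system of degrees at most $e$, let $u$ be an $L$-smooth zero of $f^{[M]}$, and let $h\ge2L$ be an integer. Then there are $\Psi_s\in\Zp[X]^n$, for $s\in\Gamma$, such that:
\begin{enumerate}
\item[(a)] $\Psi_s(0)=u(s)$ and $\Psi_s\equiv u(s)\bmod p^{h-2L}$;
\item[(b)] $f_i(\Psi_s)\equiv p^{he_i}f_i(X)$ modulo forms of degree greater than $e$;
\item[(c)] every form $G$ of degree $e$ satisfies $\sum_{s\in\Gamma}\lambda_s[G(\Psi_s)]_e=p^{he+c_0}G(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For now, treat $s_0,\dots,s_M$ as indeterminates of weight $1$, indexed cyclically by $\mathbb Z/2e$. Say that a Laurent monomial $m$ in $s$ is \emph{marked by} a set $I\subseteq\mathbb Z/2e$ if the following holds for every $k$ with $k-1\notin I$: the exponent of $s_k$ in $m$ is non-negative, and it is positive if $k\in I$. Ordinary monomials are marked by $\emptyset$. We use three facts.
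\begin{enumerate}
\item[(i)] If $m,m'$ are marked by $I,I'$, then $mm'$ is marked by $I\cup I'$.
\item[(ii)] If $m$ is marked by $I$ and has a positive exponent at $s_j$, then $m/s_{j+1}^{a}$ is marked by $I\cup\{j\}$ for all $a\ge0$.
\item[(iii)] If $m$ is marked by $I$ and $0<|I|<2e$, then $m$ has a positive exponent.
\end{enumerate}
The first two follow directly from the definition. For the third, take $k\in I$ with $k-1\notin I$.

A \emph{term of order at most $j$} will mean an element $p^{-jL}\,m\,P(X)$, where $P\in\Zp[X]$ and $m$ is a Laurent monomial which is marked by a set of size at most $j$ and whose denominator has degree at most $je$. By (i), orders add under multiplication.

By \eqref{eq:differential} and $L$-smoothness, for each $i$ and $j$ there is a vector $\nu^{ij}(s)\in\Zp[s]^n$, with $k$th entry homogeneous of degree $w_k$, such that
\begin{equation}\label{eq:inverse}
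J_f(u(s))\,\nu^{ij}(s)=p^Ls_j^{e_i}\,\mathbf e_i .
\end{equation}
Here $\mathbf e_i$ is the $i$th standard basis vector. We construct
\[
\Psi=u(s)+X+E_1+\dots+E_e\ \in\ \Qp[s^{\pm1}][X]^n
\]
so that $f(\Psi)\equiv f(X)$ modulo terms of $X$-degree greater than $e$. The $k$th entry of $E_b$ will have $X$-degree $b$ and total degree $w_k$. It will be a sum of terms of order at most $2b-1$, each marked by a non-empty set.

Since $f(u(s))=0$, the required congruence holds in $X$-degree $0$. Suppose that $E_1,\dots,E_{b-1}$ have been chosen, and let $R$ be the $X$-degree $b$ part of
\[
f(u(s)+X+E_1+\dots+E_{b-1})-f(X).
\]
We need $J_f(u(s))E_b=-R$. Expand $R$ as a sum of products of entries of $u(s)$, of $X$, and of the earlier $E_{b'}$. The products involving only $X$ cancel against $f(X)$. A product with factors from $E_{b_1},\dots,E_{b_l}$ has order at most $\sum(2b_i-1)\le2b-2$, because $\sum b_i\le b$ and each $b_i<b$. Each of its monomials in $s$ has a positive exponent. This follows from (iii) if $l\ge1$, and from the presence of a factor from $u(s)$ if $l=0$.

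For each term $\vartheta$ in this expansion of the $i$th entry of $R$, choose $j$ such that $s_j$ has a positive exponent in $\vartheta$. Let $E_b$ be the sum of the vectors
\[
-p^{-L}\,\vartheta\,s_{j+1}^{-e_i}\,\nu^{i,j+1}(s).
\]
By \eqref{eq:inverse}, this solves the equation. By (i) and (ii), it has the required shape.

Now let $G$ be a form of degree $e$, and let $\Theta(s,X)$ be the $X$-degree $e$ part of $G(\Psi)$. The products involving only $X$ sum to $G(X)$. Every other product has order at most $2e-1$, so by the same reasoning each of its monomials in $s$ has a positive exponent. Therefore $G(X)$ is the constant term of $\Theta$ as a Laurent polynomial in $s$.

Moreover, $\Theta$ is homogeneous of degree $0$ in $s$ and its denominators have degree less than $2e^2$. All its exponents thus lie in $[-2e^2,2e^2]$, and setting $s_0=1$ does not change the constant term. Choose a set $\Sigma$ of $4e^2+1$ distinct units of $\Zp$, and put $\Gamma=\{1\}\times\Sigma^M$. By Vandermonde interpolation there are $c_0\ge0$ and $\lambda_s\in\Zp$ such that $\sum_{s\in\Gamma}\lambda_s\Theta(s)$ is $p^{c_0}$ times the constant term, for every Laurent polynomial $\Theta$ of this kind.

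Finally, obtain $\Psi_s$ from $\Psi$ by evaluating at $s\in\Gamma$ and replacing each $X_k$ by $p^{hw_k}X_k$. Its part of degree $b\ge1$ has valuation at least $hb-(2b-1)L\ge h-2L$. This gives (a), and (b) and (c) follow from the identities above.
\end{proof}

\subsection{Smooth zeros of stable systems}

For the induction we must carry along a list of side congruences. It is essential that the smoothness parameter $L$ below does not depend on their precision $D$.

\begin{theorem}\label{thm:smooth}
For all integers $e\ge0$ and $\kappa,\ell\ge1$ there is an integer $L=L(e,\kappa,\ell)$, and for every $D\ge1$ there is an integer $C=C(e,\kappa,\ell,D)\ge1$, with the following property.

Let $q_1,\dots,q_W\in\Zp[X]$ be arbitrary polynomials, where $W\ge0$. Let $g$ be a system of degrees at most $e$ which is $(\kappa,T)$-stable with
\[
T_b=C\,(N_{\ge b}(g)+W).
\]
Suppose that $z\in\Zp^n$ satisfies $g(z)\equiv0\bmod p^C$ and $q(z)\equiv0\bmod p^D$. Then $g$ has an $L$-smooth zero $z'$ with $z'\equiv z\bmod p^\ell$ and $q(z')\equiv0\bmod p^D$.
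\end{theorem}

\begin{proof}
We induct on $e$. If $e=0$, the system is empty and we take $z'=z$.

Let $e\ge1$. Take $M,\Gamma,\lambda_s,c_0$ from Proposition \ref{prop:recover}, and put $\kappa'=\kappa+\kappa_0(e,M)$ as in Lemma \ref{lem:planes}. Define, in order,
\begin{gather*}
L_1=L(e-1,\kappa,\ell),\qquad \rho=\max(\ell,L_1+1),\qquad L_2=L(e-1,\kappa',\rho+1),\\
h=2L_2+2\rho,\qquad \Lambda=he+c_0+\kappa,\qquad L=L_1+\Lambda^2 .
\end{gather*}
None of these depends on $D$. Given $D$, put $D_1=D+2\Lambda^2$ and $D_2=(\rho+2)\Lambda$. Implied constants below depend only on $e,\kappa,\ell,D,p$, and $C$ will be taken sufficiently large in terms of these parameters.

Write $g=(f,F)$, where $f=g_{<e}$ and $F=(F_1,\dots,F_r)$ consists of the equations of degree $e$. Then
\begin{equation}\label{eq:thresholds}
T_e=C(r+W),\qquad T_b=C\,(N_{\ge b}(f)+r+W)\quad\text{for } b<e.
\end{equation}

\emph{Step 1: A chart for the lower degree equations.}
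Apply the inductive hypothesis to $f$ at $z$, with parameters $\kappa,\ell,D_1$ and the $r+W$ side polynomials $F_i$ and $p^{D_1-D}q_j$. This is permitted by \eqref{eq:thresholds} when $C$ is large. We obtain an $L_1$-smooth zero $z_0\equiv z\bmod p^\ell$ of $f$ at which these polynomials vanish modulo $p^{D_1}$. If $r=0$ we are done, so assume $r\ge1$.

Let $\psi(y)=z_0+p^\rho(y,\chi(y))$ be the chart of Lemma \ref{lem:chart}, and put $\Phi=F\circ\psi$. Let $\Omega$ be the set of $y$ such that all $r+W$ side polynomials vanish at $\psi(y)$ modulo $p^{D_1}$. It contains $0$, and by Lemma \ref{lem:chart}(b) it is defined by polynomials of degree less than $D_1$. By Lemma \ref{lem:warning}, $\Omega$ has measure at least $p^{-O(r+W)}$.

\emph{Step 2: Lifting a zero.}
Suppose that, for some $y\in\Omega$, the image of $J_\Phi(y)$ contains $p^{\Lambda^2}\Zp^r$. Hensel's lemma gives a zero $y'\equiv y\bmod p^{D+\Lambda^2}$ of $\Phi$. The point $z'=\psi(y')$ is a zero of $g$ satisfying the required congruences.

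The image of $J_\psi(y')$ lies in $\ker J_f(z')$, so $J_F(z')$ maps the integral vectors of this kernel onto a module containing $p^{\Lambda^2}\Zp^r$. Also, $z'$ is an $L_1$-smooth zero of $f$. Given a target vector divisible by $p^L$, we can therefore attain its $f$-coordinates with a vector in $p^{\Lambda^2}\Zp^n$, and then correct its $F$-coordinates within $\ker J_f(z')$. Thus $z'$ is $L$-smooth, as required.

We assume from now on that no such $y$ exists, and derive a contradiction.

\emph{Step 3: A local sum of products.}
By the Smith normal form, for each $y\in\Omega$ there is a primitive $\alpha\in\Zp^r$ with $\alpha J_\Phi(y)\equiv0\bmod p^{\Lambda^2}$. There are at most $p^{\Lambda^2r}$ classes of $\alpha$ modulo $p^{\Lambda^2}$. Hence a single $\alpha$ works on a subset of $\Omega$ of measure at least $p^{-O(r+W)}$. Put $G=\sum\alpha_iF_i$ and $\phi=G\circ\psi$. Lemma \ref{lem:singular} gives
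\begin{equation}\label{eq:local}
\phi(y_0+py)\equiv\sum_{j=1}^tA_j(y)B_j(y)\bmod p^\Lambda,\qquad t=O(r+W).
\end{equation}

\emph{Step 4: A plane on which the factors vanish.}
Let $z_1=\psi(y_0)$, and let $\pi$ be the linear projection $(y,v)\mapsto y$. The tuple $u^0$ with entries $u^0_k(s)=z_{1,k}\,s_0^{w_k}$ is a zero of $f^{[M]}$, and $u^0(s)=z_1$ for all $s\in\Gamma$. For $s\in\Gamma$ and each factor $H\in\{A_1,B_1,\dots,A_t,B_t\}$, consider the side polynomial
\[
p^{(\rho+1)(\Lambda-\deg H)}\,H\big(\pi(U(s)-z_1)\big)\in\Zp[U].
\]
There are $O(r+W)$ of these, and they vanish at $u^0$.

By Lemma \ref{lem:planes}, $f^{[M]}$ is $(\kappa',T)$-stable. Its degrees are at most $e-1$, and $N_{\ge b}(f^{[M]})=O(N_{\ge b}(f))$. By \eqref{eq:thresholds}, when $C$ is large we may apply the inductive hypothesis to $f^{[M]}$ at $u^0$, with parameters $\kappa',\rho+1,D_2$. We obtain an $L_2$-smooth zero $u\equiv u^0\bmod p^{\rho+1}$ of $f^{[M]}$. For $s\in\Gamma$, the vector $\eta_s:=p^{-\rho-1}\pi(u(s)-z_1)$ is integral, and the side congruences say that
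\begin{equation}\label{eq:vanish}
A_j(\eta_s)\equiv B_j(\eta_s)\equiv0\bmod p^\Lambda\qquad\text{for all } j.
\end{equation}

\emph{Step 5: A global sum of products.}
Apply Proposition \ref{prop:recover} to $f$, $u$ and $h$. Since $h-2L_2\ge\rho+1$, we have $\Psi_s\equiv z_1\bmod p^{\rho+1}$ for $s\in\Gamma$. Let $\mathcal R$ be the quotient of $\Zp[X]$ by the forms of degree greater than $e$. It is finite and free over $\Zp$, so the substitution
\[
(y,v)\longmapsto p^{-\rho}(\Psi_s-z_0)
\]
defines a homomorphism $\Zp\langle y,v\rangle\to\mathcal R$. It sends $y$ to $y_0+pY_s$, where $Y_s:=p^{-\rho-1}\pi(\Psi_s-z_1)$ is integral with constant term $\eta_s$.

Apply this homomorphism to Lemma \ref{lem:chart}(c) with $P=G$. The generators of the ideal map to $f_i(\Psi_s)=p^{he_i}f_i$. As $h\ge2\rho$, we may cancel $p^{2\rho}$. Together with \eqref{eq:local}, this gives
\[
G(\Psi_s)\equiv\phi(y_0+pY_s)\equiv\sum_{j=1}^tA_j(Y_s)B_j(Y_s)\quad\bmod\ (p^\Lambda,f)
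\]
in $\mathcal R$. By \eqref{eq:vanish}, the constant terms of all the factors vanish modulo $p^\Lambda$. Taking parts of degree $e$ and using Proposition \ref{prop:recover}(c), we find
\[
p^{he+c_0}\,G\equiv\sum_{s\in\Gamma}\sum_{j=1}^t\sum_{b=1}^{e-1}\lambda_s\,[A_j(Y_s)]_b\,[B_j(Y_s)]_{e-b}\quad\bmod\ (p^\Lambda,f).
\]
This is a congruence of the form \eqref{eq:stable} with $c=he+c_0$ and $c+\kappa=\Lambda$. Stability now gives
\[
C(r+W)=T_e\le\Lambda\,|\Gamma|\,t\,e=O(r+W).
\]
The implied constant does not depend on $C$, so this is a contradiction when $C$ is large.
\end{proof}

\section{Bounds on $v_{d,r}$}\label{sec:bounds}

\subsection{Known bounds}

The arguments of \cite{LS,Wo} reduce $r$ equations of degree $d$ to a system containing on the order of $r^2$ equations of degree $d-1$. Repeating this $d-1$ times gives the exponent $2^{d-1}$. Using a better estimate in a fixed degree, such as the bound $30r^2$ for cubic forms in \cite{DW}, changes this exponent only by a constant factor.

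Our construction also squares the number of equations at each stage. However, Theorem \ref{thm:model} pays for an equation of degree $e$ with forms of degree at most $e/2$, so there are only $\lfloor\log_2d\rfloor$ stages.

\subsection{New bounds}

\begin{theorem}\label{thm:main}
Let $K$ be a finite extension of $\Qp$, let $d\ge1$, and put $\delta=\lfloor\log_2d\rfloor$. Then $v_{d,r}(K)=O_{d,K}(r^{2^\delta})$.
\end{theorem}

\begin{proof}
If $[K:\Qp]=m$, restriction of scalars turns $r$ forms in $n$ variables over $K$ into $mr$ forms in $mn$ variables over $\Qp$. We may therefore assume that $K=\Qp$ and that the given forms $F_1,\dots,F_r$ lie in $\Zp[x_1,\dots,x_n]$.

Let $C=C(d,1,1,1)$ be the constant of Theorem \ref{thm:smooth}. Define
\[
n_\delta=(2d-1)r,\qquad n_{j-1}=Cn_j^2\quad(1\le j\le\delta),\qquad \omega_e=1/n_{\lfloor\log_2e\rfloor}.
\]
Then $\omega_1\le\dots\le\omega_d$ and $n_0=C^{2^\delta-1}((2d-1)r)^{2^\delta}$. We show that $n>dp^Cn_0$ variables suffice.

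Fix $k\ge2d-1$, and let $g=(g_1,\dots,g_N)$ be the system given by Theorem \ref{thm:model}. Part (a) of that theorem reads $\sum_i\omega_{e_i}\le1$. Hence $N_{\ge e}(g)\le n_{\lfloor\log_2e\rfloor}$, and in particular $N\le n_0$. For $2\le e\le d$ and $j=\lfloor\log_2e\rfloor$, we have
\[
\frac{\omega_e}{\omega_{\lfloor e/2\rfloor}}=\frac{n_{j-1}}{n_j}=Cn_j\ge CN_{\ge e}(g).
\]
By part (c), $g$ satisfies the stability hypothesis of Theorem \ref{thm:smooth} with $\kappa=1$ and $W=0$.

By Lemma \ref{lem:warning}, the zeros $(\xi,\eta)$ of $g$ modulo $p^C$ have measure at least $p^{-Ndp^C}>p^{-n}$. The points with $\xi\equiv0\bmod p$ have measure $p^{-n}$, so one of these zeros has $\xi$ primitive. Theorem \ref{thm:smooth}, with $\ell=1$, turns it into an exact zero whose $x$-coordinates are still primitive. By part (b), $F_1,\dots,F_r$ have a primitive common zero modulo $p^k$. This holds for every large $k$, and compactness gives a primitive common zero in $\Zp^n$.
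\end{proof}

\begin{table}[htbp]
\centering
\begin{tabular}{l|cccccccc}
\toprule
$d$ & 2&3&4&5&6&7&8&15\\
\midrule
Leep--Schmidt and Wooley & 2&4&8&16&32&64&128&16384\\
Theorem \ref{thm:main} & 2&2&4&4&4&4&8&8\\
\bottomrule
\end{tabular}
\caption{The exponent of $r$ in the general bounds. The exponent $2$ for cubic forms is due to \cite{Di,DW}.}
\end{table}

\begin{corollary}\label{cor:count}
Let $P_1,\dots,P_r\in\Zp[x_1,\dots,x_n]$ have degree at most $d$ and a common zero modulo $p^k$, where $k\ge1$. Then they have at least $p^{k(n-m)}$ common zeros modulo $p^k$, where
\[
m=v_{d,dr}(\Qp)+1=O_{d,p}\big(r^{2^{\lfloor\log_2d\rfloor}}\big).
\]
\end{corollary}

\begin{proof}
We may assume that $n\ge m$ and, after a translation, that the given zero is the origin. It suffices to count common zeros of the homogeneous components of positive degree of the $P_i$, of which there are at most $dr$.

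Let $\iota:\Zp^m\to\Zp^n$ be given by the first $m$ columns of a random element of $\mathrm{GL}_n(\Zp)$. By the choice of $m$, there is always a primitive $x$ such that $\iota(x)$ is a common zero of these components. For each fixed primitive $x$, the vector $\iota(x)$ is uniformly distributed among the primitive vectors. A union bound over the primitive classes $x$ modulo $p^k$ shows that the number of primitive common zeros modulo $p^k$ is at least
\[
\frac{p^{kn}(1-p^{-n})}{p^{km}(1-p^{-m})}\ge p^{k(n-m)}.\qedhere
\]
\end{proof}

The lower bound $v_{d,r}\ge d^2r$ leaves room for further improvement. Our argument loses a factor at each stage because Theorem \ref{thm:smooth} asks every single combination of equations to have large strength compared with the number of all equations of that degree or higher. We do not settle the following.

\begin{problem}
Is $v_{d,r}(\Qp)=O_{d,p}(r)$ for every $d$ and every prime $p$?
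\end{problem}

\end{document}
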